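\documentclass[11pt]{article}
\usepackage{fullpage,amssymb,amsmath,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}
\usepackage[capitalise]{cleveref}

\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\ee}{\mathsf e}
\newcommand{\cF}{\mathcal F}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cT}{\mathcal T}
\DeclareMathOperator{\bias}{bias}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\tr}{tr}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{question}[theorem]{Question}

\title{Multitasking Networks and Lossless Expanders:\\ Hardness of Recognition}
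\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A bipartite network can run small sets of tasks with little interference when its small vertex sets expand almost perfectly. Random networks have this property. We show that it cannot be recognized efficiently, even very approximately, unless 3SAT has randomized algorithms with running time $2^{n^\delta}$ for every $\delta>0$.

For every $\eps>0$ there is a constant $D$ for which the following two kinds of bounded degree bipartite graphs of left degree $D$ are hard to distinguish. In the first, every left set $S$ up to a linear size $k$ has at least $(D-D^\eps)|S|$ neighbors. In the second, some nonempty left set $S$ of size at most $k$ has at most $|S|/D$ neighbors. Thus lossless expanders cannot be told apart from graphs that do not expand at all. It follows that multitasking capacity at least $D^{-\eps}$ is hard to distinguish from capacity at most $D^{-1/2+\eps}$. We obtain similar gaps for LDPC codes and for the $\ell_1$ restricted isometry property.

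The proof constructs a quasi-random PCP in which only $D^\eps$ of the $D$ answers are free. Its analysis rests on an inverse theorem for the Gowers norms of functions of low rank tensors.
\end{abstract}

\section{Introduction}

Let $G=(A,B,E_G)$ be a bipartite graph. We think of $A$ as inputs or senders, of $B$ as outputs or receivers, and of each edge as a task. Tasks can be carried out together, without interference, when they form an induced matching. The following measure of the parallelism of a network was introduced in \cite{ACD17}.

\begin{definition}
The \emph{multitasking capacity} $\alpha_{\le k}(G)$ is the largest $\alpha\le 1$ such that every matching $M$ with at most $k$ edges contains an induced matching with at least $\alpha|M|$ edges.
\end{definition}

Alon, Cohen, Griffiths, Manurangsi, Reichman, Shinkar, Wagner and Yu \cite{ACG18} proved two kinds of results about this measure. They showed that random graphs yield excellent multitaskers, because small vertex sets in a random graph span few edges. They also showed that $\alpha_{\le k}$ is hard to approximate within any constant for $k=n^{1-\eps}$, where $n$ is the number of vertices on each side. These results concern very different networks. The hardness result separates capacity $1/k$ from capacity a constant times larger, and both values describe useless networks. It does not exclude an algorithm that tells a good network from a bad one.

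\begin{question}\label{q:multi}
Can a good multitasker be distinguished efficiently from a poor one?
\end{question}

The sparsity of small sets is naturally measured by vertex expansion. Write $N(S)$ for the set of neighbors of $S$.

\begin{definition}
Suppose that every vertex of $A$ has degree $D$. We call $G$ a \emph{$(k,\gamma)$-expander} if $|N(S)|\ge\gamma|S|$ for every $S\subseteq A$ with $|S|\le k$. Such a graph is called \emph{lossless} when $\gamma/D$ is close to $1$.
\end{definition}

In a lossless expander, whichever $k$ senders transmit, almost all of their links are free of collisions. The same graphs give codes with linear time decoders \cite{SS96} and sparse measurement matrices \cite{BGIKS08}. Random graphs are lossless, and explicit constructions are known \cite{CRVW02,HLMRZ25}. But no efficient way is known to check that a given graph is lossless, and eigenvalues certify expansion only up to about $D/2$ \cite{Kah95}. This leads to a more basic question.

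\begin{question}\label{q:exp}
Is there an efficient test that accepts all lossless expanders and rejects all graphs in which some small set does not expand at all?
\end{question}

We answer both questions in the negative, under a standard worst case assumption.

\subsection{Our results}

Our main result is the following reduction. It is proved in \cref{sec:exp,sec:inverse,sec:verifier}.

\begin{theorem}\label{thm:main}
For all $\eps,\delta\in(0,1)$ there are arbitrarily large constants $D$ for which the following holds. A randomized algorithm, given a 3-CNF formula of size $n$, runs in time $2^{O(n^\delta)}$ and outputs a bipartite graph $G=(A,B,E_G)$. All left degrees equal $D$, all right degrees are at most $2^{D^\eps}$, and $|A|\le 2^{D^\eps}|B|$. With $k=|B|/D^{15}$:
\begin{enumerate}
\item If the formula is satisfiable, then some nonempty $S\subseteq A$ has $|S|\le k/D$ and $|N(S)|\le |S|/D$.
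\item If the formula is unsatisfiable, then with probability at least $2/3$ the graph $G$ is a $(k,D-D^\eps)$-expander.
\end{enumerate}
\end{theorem}

Suppose that 3SAT is not in $\mathrm{BPTIME}(2^{n^{\delta_0}})$ for some $\delta_0>0$. Taking $\delta<\delta_0$, we see that no randomized polynomial time algorithm separates the two cases. This is the sense of the word \emph{hard} throughout the paper. The theorem also excludes short certificates. If every graph of the second kind had a polynomial size proof that it is not of the first kind, then unsatisfiability would have Arthur--Merlin protocols running in time $2^{n^\delta}$ for every $\delta>0$.

In \cref{sec:cons} we deduce the remaining gaps in \cref{tbl:gaps}. The second row answers \cref{q:multi}. For comparison, every graph of left degree $D$ has capacity at least $1/(2D)$, and every $D$-regular graph has a perfect matching that shows its capacity to be $O(D^{-1/2})$ \cite{ACD17}.

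\begin{table}[ht]
\centering
\begin{tabular}{||l l l||}
\hline
Quantity & Good case & Bad case\\
\hline\hline
Expansion of sets of size at most $k$ & $\ge D-D^\eps$ & $\le 1/D$\\
\hline
Multitasking capacity $\alpha_{\le k}$ & $\ge D^{-\eps}$ & $\le D^{-1/2+\eps}$\\
\hline
Distance of an LDPC code, over any field & $>k$ & $\le k/D$\\
\hline
$\min\|Hx\|_1/(D\|x\|_1)$ over $k$-sparse $x\ne0$ & $\ge 1-2D^{\eps-1}$ & $0$\\
\hline
\end{tabular}
\caption{Gaps that are hard to decide. Degrees are bounded, $k$ is linear in the number of vertices, and $H$ is the bipartite adjacency matrix.}
\label{tbl:gaps}
\end{table}

The closest earlier work is the quasi-random PCP of Khot \cite{Kho06} and its adaptation by Khot and Saket \cite{KS16}; see also the recent variant of Hair and Sahai \cite{HS26}. Under the same type of assumption as ours, \cite{KS16} shows that the smallest neighborhood of a left set of prescribed size is hard to approximate within any constant. In these PCPs a planted set of density $q$ contains all $D$ queries with probability about $q^{D-1}$. An arbitrary set of that density contains $D-1$ of the queries about as often. So these PCPs do not yield lossless expansion in the good case.

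Strong gaps for vertex expansion, bicliques and restricted isometry have been derived from the Small Set Expansion Hypothesis \cite{RS10,LRV13,Man17,NW14}. The difficulty of detecting a shrinking set in a random graph has been used as a cryptographic assumption \cite{ABW10}, and \cite{KY24} gives average case evidence against certifying expansion beyond the spectral bound. To our knowledge, \cref{thm:main} is the first negative answer to \cref{q:exp} that assumes only the worst case hardness of satisfiability.

\subsection{Our techniques}

\paragraph{A verifier with few free answers.}
We reduce the number of free answers from $D-1$ to $D^\eps$. This is in the spirit of amortized free bit complexity \cite{BGS98,Has99}, but soundness must now hold for \emph{every} small set of proof positions. In an ordinary PCP, the positions that involve a fixed set of variables already violate this requirement.

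Following Khot, we encode a solution as a polynomial of constant degree in $n^\delta$ variables. A proof position is a tensor of low multilinear rank. It is specified by a point in a vector space, but only up to a large group of changes of basis. We show that an invariant function with a large Gowers norm must correlate with a linear function of the tensor. Such linear functions are exactly the candidate proofs. A variant of the hypergraph test of Samorodnitsky and Trevisan \cite{ST09} therefore treats every other invariant set like a random set.

\paragraph{Separating true proofs from false ones.}
A satisfying assignment gives a proof of matrix rank one, whereas all nonzero proofs for an unsatisfiable formula have large rank. We add rank one noise to the queries, somewhat as in the short code graph \cite{BKS19}, and let all queries share one factor of the noise. The probability that the noise vanishes on a proof then decays exponentially with its rank. This makes true proofs far more likely to survive than false ones.

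\section{Preliminaries}\label{sec:prelim}

Logarithms are to base $2$. In \cref{sec:prelim,sec:inverse,sec:verifier} all vector spaces are finite dimensional over $\F=\F_2$, and $E=\F^t$. Random elements are uniform unless stated otherwise.

For a multilinear map $\Psi$ and a tuple $a=(a_1,\dots,a_j)$ of linear maps, put
\[
(\Psi\circ a)(e_1,\dots,e_j)=\Psi(a_1e_1,\dots,a_je_j).
\]
Tuples of linear maps are composed coordinatewise. We write $\zeta(\Psi)$ for the probability that $\Psi$ vanishes at a random input. For a multilinear form $Q$ we write $\bias(Q)=\E(-1)^Q$. Note that $\zeta(\Psi)$ is the bias of the form $\langle y,\Psi\rangle$, in which $y$ is an additional argument.

\begin{fact}\label{fact:bias}
\begin{enumerate}
\item $\bias(Q+Q')\ge\bias(Q)\bias(Q')$, and likewise for $\zeta$.
\item $\bias(Q\circ a)\ge\bias(Q)$, and likewise for $\zeta$.
\item If $\Psi\ne0$ has $j$ arguments and $a_1,\dots,a_j$ are independent random linear maps with domain $E$, then $\Pr[\Psi\circ a=0]\le j2^{-t}$.
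\end{enumerate}
\end{fact}

The first item is Lovett's subadditivity theorem for analytic rank \cite{Lov19}. The others follow by treating one argument at a time. For the second, the bias of a linear form is $1$ or $0$ according as the form is zero or not. For the third, a nonzero linear form vanishes on the image of $a_i$ with probability $2^{-t}$.

The Gowers norms of a function $g:W\to\mathbb C$ on a vector space are defined by
\[
\|g\|_{U^j}^{2^j}=\E_{x,h_1,\dots,h_j}\prod_{\omega\in\{0,1\}^j}\mathsf C^{|\omega|}g\Big(x+\sum_i\omega_ih_i\Big),
\]
where $\mathsf C$ is complex conjugation. They increase with $j$, and $\|g\|_{U^1}=|\E g|$. We use the Gowers--Cauchy--Schwarz inequality \cite{TV06} and the following standard consequence. If $|b_i|\le1$ and $b_i$ does not depend on $h_i$, then for every $x$,
\begin{equation}\label{eq:box}
\Big|\E_{h}\,g(x+h_1+\dots+h_j)\prod_{i=1}^jb_i(h)\Big|\le\|g\|_{U^j}.
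\end{equation}

A function $P:W\to\mathbb R/\mathbb Z$ has \emph{degree at most $j$} if all its additive derivatives of order $j+1$ vanish. Its derivative of order $j$ is then symmetric and additive in each of the $j$ directions, and takes values in $\{0,1/2\}$. We regard it as a multilinear form $d^jP$ over $\F$. Write $\ee(P)=\exp(2\pi iP)$. Then
\begin{equation}\label{eq:poly}
|\E\,\ee(P)|^{2^j}\le\bias(d^jP),\qquad
|\E\,g\,\ee(-P)|\cdot\bias(d^jP)\le\|g\|_{U^j}.
\end{equation}
The first inequality holds because $\bias(d^jP)=\|\ee(P)\|_{U^j}^{2^j}$. The second is the Gowers--Cauchy--Schwarz inequality with $g$ at $\omega=0$ and $\ee(P)$ at all other vertices of the cube.

\begin{theorem}[Tao and Ziegler \cite{TZ12}]\label{thm:TZ}
For all $j\ge1$ and $\eta>0$ there is $c>0$ with the following property. If $W$ is any vector space, $|g|\le1$ and $\|g\|_{U^{j+1}}\ge\eta$, then $|\E\,g\,\ee(-P)|\ge c$ for some $P$ of degree at most $j$.
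\end{theorem}

\section{Hardness results for lossless expansion}\label{sec:exp}

We first state the properties of our verifier and derive \cref{thm:main} from them. The set $\Omega$ consists of the proof positions, and $\cT$ lists the possible query tuples.

\begin{theorem}\label{thm:pcp}
For all $\eps,\delta\in(0,1)$ there are arbitrarily large constants $m,D$ with $m\le D^{\eps/2}$ for which the following holds. A deterministic algorithm, given a 3-CNF formula of size $n$, outputs in time $2^{O(n^\delta)}$ a set $\Omega$ and a multiset $\cT$ of $D$-tuples from $\Omega$. The entries of a random tuple are pairwise independent and have a common distribution $\nu$. Moreover:
\begin{enumerate}
\item If the formula is satisfiable, then some $T\subseteq\Omega$ with $\nu(T)\le D^{-20}$ contains all entries of at least a $D^{-m/100}$ fraction of the tuples.
\item If the formula is unsatisfiable and $\nu(T)\le D^{-10}$, then at most a $D^{-m}$ fraction of the tuples have $m$ or more entries in $T$.
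\end{enumerate}
\end{theorem}

We replace each position by a cloud of vertices and connect to the clouds at random. The division into heavy and light clouds below follows the analysis of lossless expander constructions such as \cite{Gol24}.

\begin{proof}[Proof of \cref{thm:main}]
Take $m$ large and put $\Lambda=\lceil D^{m/100}\rceil$. Let $B_0$ have $D^{20}|\cT|$ vertices, divided into clouds of size $\nu(\omega)|B_0|$ for $\omega\in\Omega$. Every nonempty cloud has at least $D^{20}$ vertices. Let $A$ contain $\Lambda D^{20}$ copies of each tuple, so that $|A|=\Lambda|B_0|$. For each of its entries $\omega$ in turn, a left vertex chooses a random neighbor in the cloud of $\omega$, among the vertices it has not yet chosen.

Next, split each right vertex of degree $d>\Lambda D$ into $\lceil d/(\Lambda D)\rceil$ vertices of degree at most $\Lambda D$. Call the resulting right side $B$. The clouds of a set $T\subseteq\Omega$ receive exactly $\nu(T)D|A|$ edges, so they turn into at most $2\nu(T)|B_0|$ vertices. In particular $|B_0|\le|B|\le2|B_0|$. The bounds on the degrees and on $|A|$ hold because $\Lambda D\le2^{D^\eps}$.

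Suppose that the formula is satisfiable. At least $D^{-m/100}|A|\ge|B_0|$ left vertices have all their entries in the planted set $T$. Let $S$ consist of $|B_0|/D^{16}$ of them. Then $|S|\le k/D$ and $|N(S)|\le2D^{-20}|B_0|\le|S|/D$.

Suppose now that the formula is unsatisfiable. Splitting never decreases $|N(S)|$, so we analyze the graph before splitting. Fix $S\subseteq A$ of size $\ell$, where $1\le\ell\le k$, and put
\[
y=D\ell/|B_0|\le D^{-13},\qquad \tau=D^{-2}y^{1/m}.
\]
Call a cloud \emph{heavy} if the number of edges it receives from $S$ exceeds $\tau$ times its size, and \emph{light} otherwise. This does not depend on the random choices. The set $T$ of positions with heavy clouds satisfies $\nu(T)\le y/\tau=D^2y^{1-1/m}$.

We claim that at most $\ell/D=y|B_0|/D^2$ left vertices have $m$ or more entries in $T$. If $y\ge D^{-m/2}$, then $\nu(T)\le D^{5/2}y\le D^{-10}$. By \cref{thm:pcp} the number of such vertices is at most $\Lambda|B_0|D^{-m}\le y|B_0|/D^2$. If $y<D^{-m/2}$, then $\nu(T)\le D^2y^{3/4}$. By pairwise independence, the number of left vertices with two or more entries in $T$ is at most
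\[
\Lambda|B_0|D^2\nu(T)^2\le\Lambda|B_0|D^6y^{3/2}\le y|B_0|/D^2.
\]
This proves the claim. Hence at most $\ell+(m-1)\ell=m\ell$ edges from $S$ enter heavy clouds.

Expose the edges from $S$ one at a time. Given the past, an edge that enters a light cloud hits the endpoint of an earlier edge with probability at most $\tau$. The probability of $m\ell$ such repetitions is at most
\[
\binom{D\ell}{m\ell}\tau^{m\ell}\le(D\tau)^{m\ell}=(D^{-m}y)^\ell.
\]
There are at most $(e\Lambda D/y)^\ell$ sets of size $\ell$, and $\sum_{\ell\ge1}(e\Lambda D^{1-m})^\ell\le1/9$. So with probability at least $8/9$, every $S$ of size at most $k$ has $|N(S)|\ge(D-2m)|S|\ge(D-D^\eps)|S|$.
\end{proof}

\section{An inverse theorem for functions of low rank tensors}\label{sec:inverse}

Fix $r\ge1$ and vector spaces $V,Y$. Put
\[
W_0=E^{\otimes r}\otimes Y^*,\qquad W_1=\dots=W_r=\Hom(E,V),\qquad W=W_0\oplus W_1\oplus\dots\oplus W_r.
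\]
A point of $W$ is written $x=(z,a)$ with $a=(a_1,\dots,a_r)$. It represents the tensor obtained from $z$ by applying $a_i$ to the $i$th factor. The space $W_0$ is dual to the space of multilinear maps $E^r\to Y$. For a multilinear map $F:V^r\to Y$ we can therefore define
\[
P_F(z,a)=\langle z,F\circ a\rangle,\qquad \chi_F=(-1)^{P_F}.
\]
The group $\Gamma=\GL(E)^r$ acts linearly on $W$ by
\[
\gamma(z,a)=\big((\gamma_1\otimes\dots\otimes\gamma_r\otimes I)z,\ a\gamma^{-1}\big).
\]
This action preserves each summand $W_i$, and every $\chi_F$ is invariant under it. The next theorem says that these functions are the only obstructions to the uniformity of an invariant function.

\begin{theorem}\label{thm:inverse}
For all $r\ge1$ and $\eta>0$ there is $c>0$ such that the following holds for all sufficiently large $t$ divisible by $r+2$, and for all $V$ and $Y$. If $g:W\to[-1,1]$ is $\Gamma$-invariant and $\|g\|_{U^{r+2}}\ge\eta$, then $|\E\,g\chi_F|\ge c$ for some multilinear $F:V^r\to Y$, possibly zero.
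\end{theorem}

In this section $X\gg1$ means that $X$ is at least a positive constant depending only on $r$ and $\eta$. We take $t$ large in terms of these constants.

For a $j$-linear form $Q$ on $W$, let $Q^\gamma(h_1,\dots,h_j)=Q(\gamma h_1,\dots,\gamma h_j)$. For $\mathbf i\in\{0,\dots,r\}^j$, let $Q_{\mathbf i}$ be the form obtained by projecting the $l$th argument to $W_{i_l}$ for every $l$. Thus $Q=\sum_{\mathbf i}Q_{\mathbf i}$.

\begin{claim}\label{claim:almost}
Let $1\le j\le r+1$, let $g:W\to[-1,1]$ be invariant, and let $P$ have degree at most $j$, with $|\E\,g\,\ee(-P)|\gg1$. Put $Q=d^jP$. Then $\bias(Q_{\mathbf i}+Q_{\mathbf i}^\gamma)\gg1$ for all $\mathbf i$ and all $\gamma\in\Gamma$. If $\mathbf i$ omits one of the values $0,\dots,r$, then $\bias(Q_{\mathbf i})\gg1$.
\end{claim}

\begin{proof}
By invariance, $g$ has the same correlation with $\E_\gamma\,\ee(P(\gamma x))$ as with $\ee(P)$. The Cauchy--Schwarz inequality gives $\E_\gamma\E_x\,\ee(P(\gamma x)-P(x))\gg1$. By \eqref{eq:poly}, there is a constant $c_1\gg1$ such that
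\[
\Gamma_0=\{\gamma:\bias(Q+Q^\gamma)\ge c_1\}
\]
has density at least $c_1$ in $\Gamma$. This set contains the identity and is closed under inverses.

The subgroup generated by $\Gamma_0$ has index at most $1/c_1$. For large $t$ the group $\GL(E)$ is simple and has order greater than $\lfloor1/c_1\rfloor!$. Hence each factor of $\Gamma$ acts trivially on the cosets, and $\Gamma_0$ generates $\Gamma$. In a shortest word over $\Gamma_0$, the prefixes of lengths $0,3,6,\dots$ give disjoint translates of $\Gamma_0$. So every $\gamma$ is a product of at most $3/c_1$ elements of $\Gamma_0$. Since
\[
Q+Q^{\gamma\gamma'}=(Q+Q^\gamma)^{\gamma'}+(Q+Q^{\gamma'}),
\]
\cref{fact:bias}(1) gives $\bias(Q+Q^\gamma)\gg1$ for all $\gamma$. The action commutes with the projections, so \cref{fact:bias}(2) gives the first assertion.

Suppose that $\mathbf i$ omits a value. Then there is $l\in[r]$ such that exactly one of $0$ and $l$ occurs in $\mathbf i$. Let $q=2^{r+2}$. Regard $E$ as a vector space over $\F_q$, and embed $\F_q^*$ in the $l$th factor of $\Gamma$. Put $\mu=\lambda$ if $0$ occurs, and $\mu=\lambda^{-1}$ if $l$ occurs. For fixed arguments, $Q_{\mathbf i}^\lambda$ is obtained by letting $\mu$ act on at least one and at most $r+1$ of them, and this action is additive in $\mu$. So it is a polynomial of degree at most $r+1$ in $\mu\in\F_q\cong\F^{r+2}$ that vanishes at $0$. Such a polynomial sums to zero over $\F^{r+2}$, and hence $\sum_{\lambda\in\F_q^*}Q_{\mathbf i}^\lambda=0$. As $q-1$ is odd,
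\[
Q_{\mathbf i}=\sum_{\lambda\in\F_q^*}(Q_{\mathbf i}+Q_{\mathbf i}^\lambda).
\]
The second assertion follows from \cref{fact:bias}(1).
\end{proof}

The next claim replaces an almost invariant form by an invariant one, with a loss that does not depend on $t$.

\begin{claim}\label{claim:stable}
Let $\psi$ be a multilinear map from $W_1\times\dots\times W_r$ to the space of multilinear maps $E^r\to Y$. Suppose that $\Pr_a[\psi(a\gamma)=\psi(a)\circ\gamma]\ge c$ for every $\gamma\in\Gamma$. If $t$ is large in terms of $c$ and $r$, then $\Pr_a[\psi(a)=F\circ a]\ge c/4$ for some multilinear $F:V^r\to Y$.
\end{claim}

\begin{proof}
We first compare $\GL(E)$ with $\End(E)$. A nonzero linear functional on $\End(E)$ restricts to a nonzero form $\xi$ on some column. Given the other columns of a random invertible matrix, this column is uniform on the complement of a random hyperplane. The corresponding character has conditional mean zero unless that hyperplane is $\ker\xi$. So every nontrivial character has mean at most $2^{1-t}$ in absolute value on $\GL(E)$. It follows that the densities of a subspace in $\GL(E)$ and in $\End(E)$ differ by at most $2^{1-t}$. Replacing one argument at a time, we obtain
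\begin{equation}\label{eq:fool}
\Big|\Pr_{h\in\Gamma}[\Xi(h)=0]-\zeta(\Xi)\Big|\le r2^{1-t}
\end{equation}
for every multilinear map $\Xi$ on $\End(E)^r$.

Fix \emph{any} $a$. For each $\gamma$, \cref{fact:bias}(2) shows that $\psi(ah\gamma)=\psi(ah)\circ\gamma$ for at least a $c$ fraction of $h\in\End(E)^r$. By \eqref{eq:fool} and averaging, some $h_0\in\Gamma$ satisfies this equation for at least a $c-r2^{1-t}$ fraction of $\gamma\in\Gamma$. Put $f(a)=\psi(ah_0)\circ h_0^{-1}$. Substituting $h=h_0\gamma$ and applying \eqref{eq:fool} again gives
\begin{equation}\label{eq:decode}
\zeta\big(h\mapsto\psi(ah)+f(a)\circ h\big)\ge c/2.
\end{equation}

If $\Theta:E^r\to Y$ is a nonzero multilinear map, then $\zeta(h\mapsto\Theta\circ h)\le r2^{-t}<(c/2)^3$ by \cref{fact:bias}(3). Adding two instances of \eqref{eq:decode} and using \cref{fact:bias}(1) now shows that \eqref{eq:decode} determines $f(a)$ uniquely. Adding three instances shows that $f$ is additive in each $a_i$. Substituting $h'h$ for $h$ and using \cref{fact:bias}(2) and uniqueness shows that
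\[
f(ah')=f(a)\circ h'\qquad\text{for all }h'\in\End(E)^r.
\]

Choose $e\in E$ and $\xi\in E^*$ with $\xi(e)=1$. For a vector $v$, let $\hat v$ be the linear map $u\mapsto\xi(u)v$ with domain $E$. Define $F(v_1,\dots,v_r)=f(\hat v_1,\dots,\hat v_r)(e,\dots,e)$. Taking $h'_i=\hat e_i$ for arbitrary $e_i\in E$, we get
\[
f(a)(e_1,\dots,e_r)=f(ah')(e,\dots,e)=F(a_1e_1,\dots,a_re_r).
\]
Thus $f(a)=F\circ a$. Finally, $ah$ is uniform when $a$ is uniform and $h\in\Gamma$. Averaging \eqref{eq:decode} over $a$ and using \eqref{eq:fool} completes the proof.
\end{proof}

\begin{proof}[Proof of \cref{thm:inverse}]
We start with the following implication, for invariant $g':W\to[-1,1]$ and $1\le j\le r$:
\begin{equation}\label{eq:lower}
\|g'\|_{U^{j+1}}\gg1\quad\Longrightarrow\quad\|g'\|_{U^j}\gg1.
\end{equation}
By \cref{thm:TZ}, the function $g'$ correlates with $\ee(P')$ for some $P'$ of degree at most $j$. Every index $\mathbf i$ of length $j$ omits a value. So $\bias(d^jP')\gg1$ by \cref{claim:almost} and \cref{fact:bias}(1), and \eqref{eq:poly} gives \eqref{eq:lower}.

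Now apply \cref{thm:TZ} to $g$, obtaining $P$ of degree at most $r+1$, and let $Q=d^{r+1}P$. The component $Q_{(0,1,\dots,r)}$ has the form $\langle z,\psi(a)\rangle$ with $\psi$ multilinear. The bias of its sum with its translate by $\gamma$ equals $\Pr_a[\psi(a\gamma)=\psi(a)\circ\gamma]$. By \cref{claim:almost,claim:stable}, there is $F$ such that $\langle z,\psi(a)+F\circ a\rangle$ has bias $\gg1$.

Consider the components of $d^{r+1}(P-P_F/2)$. If $\mathbf i$ is a permutation of $(0,\dots,r)$, then by symmetry the component is $\langle z,\psi(a)+F\circ a\rangle$ with its arguments permuted. Otherwise it is $Q_{\mathbf i}$, and $\mathbf i$ omits a value. In both cases its bias is $\gg1$. Hence $\bias(d^{r+1}(P-P_F/2))\gg1$.

The invariant function $g\chi_F$ correlates with $\ee(P-P_F/2)$, so \eqref{eq:poly} gives $\|g\chi_F\|_{U^{r+1}}\gg1$. Applying \eqref{eq:lower} for $j=r,r-1,\dots,1$ yields $|\E\,g\chi_F|\gg1$.
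\end{proof}

\section{Construction of the verifier}\label{sec:verifier}

In this section we prove \cref{thm:pcp}. Throughout, let
\[
R=2^{16},\qquad \kappa=\lceil160/\delta\rceil,\qquad r=6\kappa.
\]

\subsection{Encoding a formula by multilinear maps}

We begin with a gap for matrix rank. Linearizations of this kind appear in the work of Khot and Saket on superpositions of assignments \cite{KS17}. We include a proof of the version we need.

\begin{lemma}\label{lem:rank}
Given a 3-CNF formula on $n$ variables, one can compute in polynomial time a space $\cC$ of symmetric matrices of order at most $(n+1)^{80}$ with the following properties. If the formula is satisfiable, then $\cC$ contains a matrix of rank one. Otherwise every nonzero matrix in $\cC$ has rank at least $R$.
\end{lemma}

\begin{proof}
Let $\mathcal P_d$ be the space of functions $\F^n\to\F$ of degree at most $d$. Consider the linear functionals $\mu$ on $\mathcal P_{160}$ such that $\mu(pc)=0$ whenever $p\in\mathcal P_{157}$ and $c$ is the indicator that some given clause is false. Let $\cC$ consist of the bilinear forms $(p,p')\mapsto\mu(pp')$ on $\mathcal P_{80}$. Evaluation at a satisfying assignment gives a form of rank one.

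Suppose that the formula is unsatisfiable and $\mu\ne0$. Choose an inclusion-minimal set $I$ whose monomial $x_I$ has $\mu(x_I)=1$. For $J,J'\subseteq I$ of size $\lfloor|I|/2\rfloor$, we have $\mu(x_Jx_{I\setminus J'})=1$ exactly when $J=J'$. If $|I|\ge32$, this gives an identity submatrix of order at least $R$. So assume that $|I|\le31$.

Let $p$ be the indicator of a subcube of codimension at most $77$, with $\mu(p)=1$. The assignment $x_i=\mu(px_i)$ falsifies some clause. Split the subcube according to the values of the variables in that clause. The values of $\mu$ on the parts sum to $1$. If only one part had value $1$, it would be the part selected by this assignment. That part falsifies the clause, so its value is $0$, a contradiction. Hence at least two parts have value $1$.

Start from $x_I$ and split for $16$ rounds. We obtain $R$ disjoint subcubes of codimension at most $79$, each of value $1$. Their indicators give an identity matrix of order $R$.
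\end{proof}

Next we make membership in $\cC$ locally checkable, by a version of the sum-check protocol \cite{LFKN92}. We view an $r$-linear form on $V$ as a matrix whose rows correspond to the first $\kappa$ arguments and whose columns correspond to the others. Its \emph{rank} is the rank of this matrix. For a space $\cF$ of multilinear maps, write $\cF\circ a=\{F\circ a:F\in\cF\}$.

\begin{lemma}\label{lem:encode}
Fix $b\in\mathbb N$. Given a 3-CNF formula of size $n$, one can compute in polynomial time coordinate spaces $V,Y$ of dimension $O(n^\delta)$ and a space $\cF$ of multilinear maps $V^r\to Y$ with the following properties. Here $F^1,\dots,F^b$ denote the first $b$ coordinates of $F$.
\begin{enumerate}
\item If the formula is satisfiable, there are a form $\phi\otimes\phi'$ of rank one and $F_1,\dots,F_b\in\cF$ such that $F_i^i=\phi\otimes\phi'$, and $F_i^j=0$ for $j\in[b]\setminus\{i\}$.
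\item If the formula is unsatisfiable, then for every nonzero $F\in\cF$, some $F^i$ with $i\in[b]$ has rank at least $R$.
\item If a multilinear map $F:V^r\to Y$ is not in $\cF$, then $\Pr_a[F\circ a\in\cF\circ a]\le2r2^{-\lfloor t/2\rfloor}$.
\end{enumerate}
\end{lemma}

\begin{proof}
It suffices to treat $b=1$, and then take the direct sum of $b$ copies and reorder the coordinates. Let $V=\F^N$ with $N=\lceil(n+1)^{80/\kappa}\rceil=O(n^{\delta/2})$. After padding with zeros, the matrices in $\cC$ become $2\kappa$-linear forms $\Phi$ on $V$. Since $\cC$ is a proper subspace, we can write its parity checks as a nonzero $4\kappa$-linear form $H$. That is, $\Phi\in\cC$ if and only if
\[
\sum_{\mathbf j\in[N]^{2\kappa}}\Phi(e_{\mathbf j})H(e_{\mathbf j},\mathbf w)=0\qquad\text{for all }\mathbf w\in V^{2\kappa},
\]
where $e_{\mathbf j}$ is the corresponding tuple of unit vectors.

We consider multilinear maps $F=(G_0,K_1,\dots,K_{2\kappa})$ of $\mathbf x,\mathbf y,\mathbf w\in V^{2\kappa}$. Here $G_0$ is scalar and each $K_i$ takes values in $N\times N$ matrices, so $\dim Y=1+2\kappa N^2$. Put $G_i=\tr K_i$ for $i\ge1$. Let $v[1]$ be the first coordinate of $v$, and let $\mathbf x^{i\to u}$ be $\mathbf x$ with its $i$th vector replaced by $u$. The space $\cF$ is defined by the identities
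\begin{align*}
G_0(\mathbf x,\mathbf y,\mathbf w)H(\mathbf y',\mathbf w')&=G_0(\mathbf x,\mathbf y',\mathbf w')H(\mathbf y,\mathbf w),\\
u^{\mathsf T}K_i(\mathbf x,\mathbf y,\mathbf w)v&=x_i[1]\,y_i[1]\,G_{i-1}(\mathbf x^{i\to u},\mathbf y^{i\to v},\mathbf w)\qquad(1\le i\le2\kappa),\\
G_{2\kappa}(\mathbf x,\mathbf y,\mathbf w)&=0.
\end{align*}
The first says that $G_0=\Phi(\mathbf x)H(\mathbf y,\mathbf w)$ for some $\Phi$. The second determines all the $K_i$ from $G_0$. Each step contracts one pair of arguments, so
\[
G_{2\kappa}=\Big(\prod_ix_i[1]\,y_i[1]\Big)\sum_{\mathbf j}\Phi(e_{\mathbf j})H(e_{\mathbf j},\mathbf w).
\]
The third identity therefore says that $\Phi\in\cC$. Thus $\cF$ is isomorphic to $\cC$, and $G_0$ has the same rank as $\Phi$. The first two properties follow from \cref{lem:rank}.

If $F\notin\cF$, then the difference of the two sides of some identity is a nonzero multilinear form. This form involves at most two vectors for each of the $r$ arguments of $F$. If $F\circ a\in\cF\circ a$, it vanishes whenever the vectors for the $i$th argument lie in the image of $a_i$, for every $i$. Use two disjoint sets of $\lfloor t/2\rfloor$ columns of $a_i$ for the two vectors. \cref{fact:bias}(3) gives the third property.
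\end{proof}

\subsection{The queries}

Let $s$ be a sufficiently large constant, depending on $\eps$ and $\delta$, and put
\[
m=\lfloor s^{r+3/2}\rfloor,\quad D=m^{\lceil2/\eps\rceil},\quad \theta=D^{-10},\quad
b=\lceil21\log D\rceil,\quad L=(r+2)\lceil\log^3s\rceil.
\]
Then $\log D=O(\log s)$ and $(Ls)^{r+1}\le m/10^4$. The constant $t$ is chosen last, and is a large multiple of $r+2$. We write $o(1)$ for a quantity that tends to $0$ as $t\to\infty$, uniformly over all formulas and all sets of positions.

For a word $\sigma\in[s]^L$, let $v_\sigma\in\F^{[L]\times[s]}$ be the indicator vector of $\{(i,\sigma_i):i\in[L]\}$. The \emph{rank} of a set of words is the dimension of the span of the tensors $v_\sigma^{\otimes\kappa}$. We call the set \emph{independent} if these tensors are linearly independent.

Start with $\Sigma=[s]^L$. As long as $\Sigma$ has a subset of relative size at least $\theta$ whose rank is less than half the rank of $\Sigma$, pass to that subset. The process stops after at most $\kappa\log(Ls)$ steps. Let $\rho$ be the rank of the final set $\Sigma$. Then $\rho\le(Ls)^\kappa\le m/10^4$, and
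\begin{equation}\label{eq:sigma}
|\Sigma|\ge2^{-O(\log^2s)}s^L\ge2D.
\end{equation}
Moreover, a subspace of dimension less than $\rho/2$ contains $v_\sigma^{\otimes\kappa}$ for less than a $\theta$ fraction of $\sigma\in\Sigma$. Put
\[
M=\Big\lfloor\frac{m\log D}{200\rho}\Big\rfloor,\qquad\text{so that}\qquad M\ge\frac{m\log D}{400\rho}\ge\log D.
\]

Apply \cref{lem:encode} and form the space $W$ of \cref{sec:inverse}. The \emph{position} of $x\in W$ is the linear functional $[x]:F\mapsto P_F(x)$ on $\cF$. This identification of points is a form of folding \cite{BGS98}. Let $\Omega$ be the set of positions, and let $\nu$ be the distribution of $[x]$ for random $x$. A tuple is generated as follows.
\begin{enumerate}
\item Choose independent random $h_{i,c}\in W$ for $i\in[L]$ and $c\in[s]$, and $X_1,\dots,X_M\in E^{\otimes\kappa}$. For a word $\sigma$, write
\[
x_\sigma=(z_\sigma,a_\sigma)=\sum_{i=1}^Lh_{i,\sigma_i}.
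\]
\item Choose a random sequence of $D$ distinct words from $\Sigma$.
\item For each chosen word $\sigma$, choose fresh random $X'_{l,i}\in E^{\otimes(r-\kappa)}$ for $l\in[M]$ and $i\in[b]$. Put
\[
\xi_\sigma=\sum_{l,i}X_l\otimes X'_{l,i}\otimes e_i^*\in W_0,
\]
where $e_i^*$ is the $i$th coordinate functional on $Y$. The corresponding entry of the tuple is $[x_\sigma+\xi_\sigma]$.
\end{enumerate}
Let $\cT$ list the outcomes for all choices. Since $\dim W=O(n^\delta)$, this takes time $2^{O(n^\delta)}$. If $\sigma_i\ne\sigma'_i$, then $h_{i,\sigma_i}$ occurs only in $x_\sigma$ and $h_{i,\sigma'_i}$ occurs only in $x_{\sigma'}$. So the entries are pairwise independent with distribution $\nu$.

We record two identities. First,
\begin{equation}\label{eq:noise}
P_F(x_\sigma+\xi_\sigma)=P_F(x_\sigma)+\sum_{l,i}(F^i\circ a_\sigma)(X_l,X'_{l,i}).
\end{equation}
Second, by \cref{fact:bias}(3),
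\begin{equation}\label{eq:mean}
\E\chi_F=\Pr_a[F\circ a=0]=o(1)\qquad\text{for }F\ne0.
\end{equation}

\subsection{Completeness}

Suppose that the formula is satisfiable. Take $F_1,\dots,F_b$ from \cref{lem:encode}, and let $T$ be the set of positions that vanish on all of them. They are linearly independent, so \eqref{eq:mean} gives $\nu(T)\le2^{-b}+o(1)\le D^{-20}$. By \eqref{eq:noise}, the entire tuple lies in $T$ if
\[
P_{F_i}(x_\sigma)=0\quad\text{and}\quad(\phi\circ a_\sigma)(X_l)=0\qquad\text{for all }i\in[b],\ l\in[M],\ \sigma\in\Sigma.
\]
Here $\phi$ is composed with the first $\kappa$ maps of $a_\sigma$.

Fix the components of all $h_{i,c}$ outside $W_0$. The first conditions are then homogeneous linear equations in the $W_0$ components. They have rank at most $b(Ls)^{r+1}$, because $P_{F_i}(x_\sigma)$ is a linear function of $v_\sigma^{\otimes(r+1)}$. The second conditions are homogeneous linear equations in the $X_l$. They have rank at most $M\rho$, because $\phi\circ a_\sigma$ is a linear function of $v_\sigma^{\otimes\kappa}$. So all conditions hold with probability at least
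\[
2^{-b(Ls)^{r+1}-M\rho}\ge D^{-m/100}.
\]

\subsection{Soundness}

Suppose that the formula is unsatisfiable, and fix $T$ with $\nu(T)\le\theta$. Let $g(x)$ be the indicator of $[x]\in T$. We will show that any $m$ prescribed entries all lie in $T$ with probability at most $D^{-2m}$. A union bound over at most $D^m$ choices then gives the second item of \cref{thm:pcp}.

We first use the usual energy increment argument to replace $g$ by a function of boundedly many proofs.

\begin{claim}\label{claim:decomp}
There are a subspace $\cD\subseteq\cF$, of dimension bounded independently of $t$, $n$ and $T$, and a function $g_0=\sum_{F\in\cD}c_F\chi_F$ with values in $[0,1]$, such that
\[
\|g-g_0\|_{U^{r+2}}\le D^{-3m},\qquad\sum_Fc_F^2\le1,\qquad c_0\le2\theta.
\]
\end{claim}

\begin{proof}
Start with $\cD=\{0\}$, and always let $g_0$ be the conditional expectation of $g$ given $(P_F)_{F\in\cD}$. Then $g-g_0$ depends only on the position, so it is $\Gamma$-invariant. If its norm exceeds $D^{-3m}$, \cref{thm:inverse} gives $F$ with $|\E(g-g_0)\chi_F|\ge c$, where $c>0$ depends only on $r,m,D$.

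For fixed $a$, the function $g-g_0$ is unchanged when we add to $z$ an element annihilating $\cF\circ a$. So $\E_z(g-g_0)\chi_F=0$ unless $F\circ a\in\cF\circ a$. For large $t$, the third item of \cref{lem:encode} therefore forces $F\in\cF$. Adding $F$ to $\cD$ increases $\E g_0^2$ by at least $c^2$. Thus the process stops with $\dim\cD\le c^{-2}$.

The final $g_0$ is the composition of the map $x\mapsto[x]|_{\cD}$ with a function $\cD^*\to[0,1]$. The Fourier expansion of this function gives the $c_F$, and Parseval's identity gives $\sum c_F^2\le1$. By \eqref{eq:mean}, $c_0=\E g_0+o(1)=\nu(T)+o(1)\le2\theta$.
\end{proof}

Let $H_\sigma$ be the expectation of $g_0(x_\sigma+\xi_\sigma)$ over the fresh vectors $X'_{l,i}$. By \eqref{eq:noise},
\[
H_\sigma=c_0+\sum_{F\in\cD\setminus\{0\}}c_F\,\iota_\sigma(F)\,\chi_F(x_\sigma),
\]
where $\iota_\sigma(F)$ is the indicator that $(F^i\circ a_\sigma)(X_l,\cdot)=0$ for all $i\in[b]$ and $l\in[M]$. The next claim is the only place where unsatisfiability is used.

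\begin{claim}\label{claim:moment}
For every independent set $I$ of words,
\[
\E\prod_{\sigma\in I}(H_\sigma-c_0)^2\le2^{-RM|I|}+o(1).
\]
\end{claim}

\begin{proof}
Let $j\in\{\kappa,r\}$, and let $\Psi_\sigma$, for $\sigma\in I$, be $j$-linear maps on $V$ that are not all zero. We claim that
\begin{equation}\label{eq:indep}
\Pr\Big[\sum_{\sigma\in I}\Psi_\sigma\circ a_\sigma=0\Big]=o(1),
\end{equation}
where only the first $j$ maps of $a_\sigma$ are used. The tensors $v_\sigma^{\otimes j}$ are linearly independent. Hence $\sum_\sigma v_\sigma^{\otimes j}\otimes\Psi_\sigma$ is a nonzero $j$-linear map on $V^{Ls}$. For each argument, stack the corresponding components of all the $h_{i,c}$ into one random map $E\to V^{Ls}$. Composing with these maps gives the sum in \eqref{eq:indep}, so \cref{fact:bias}(3) applies.

Expand the product in the claim. There are boundedly many terms, indexed by nonzero $F_\sigma,F'_\sigma\in\cD$ for $\sigma\in I$. Adding a common random element of $W_0$ to $h_{1,1},\dots,h_{1,s}$ preserves the distribution and adds that element to every $z_\sigma$. So a term averages to zero unless $\sum_\sigma(F_\sigma+F'_\sigma)\circ a_\sigma=0$. By \eqref{eq:indep}, the terms with some $F_\sigma\ne F'_\sigma$ contribute $o(1)$. Since $\sum c_F^2\le1$, it remains to prove that for all nonzero $F_\sigma\in\cF$,
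\[
\Pr[\iota_\sigma(F_\sigma)=1\text{ for all }\sigma\in I]\le2^{-RM|I|}+o(1).
\]

For each $\sigma$ choose a coordinate $F_\sigma^i$ of rank at least $R$, and choose $R$ linearly independent rows of it. Compose its last $r-\kappa$ arguments with the corresponding maps of $a_\sigma$. By \cref{fact:bias}(3) and a union bound over $2^R$ linear combinations, these rows remain independent with probability $1-o(1)$. Condition on the maps for the last $r-\kappa$ arguments, assuming that this happens for every $\sigma\in I$. We can then choose $R$ independent columns $\phi_{\sigma,1},\dots,\phi_{\sigma,R}$ of the composed matrix. They are $\kappa$-linear forms on $V$.

The maps for the first $\kappa$ arguments are still uniform. By \eqref{eq:indep} and a union bound over $2^{R|I|}$ combinations, the $R|I|$ functionals $\phi_{\sigma,j}\circ a_\sigma$ on $E^{\otimes\kappa}$ are independent with probability $1-o(1)$. The event in question requires all of them to vanish at each of $X_1,\dots,X_M$. This has probability $2^{-RM|I|}$.
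\end{proof}

Divide $[L]$ into $\lceil\log^3s\rceil$ groups of $r+2$ coordinates, and put $\rho'=\lceil\rho/2\rceil$. Call a sequence of $m$ distinct words \emph{typical} if it satisfies both of the following.
\begin{enumerate}
\item[(a)] There is a group on which at least $3m/4$ of the words have distinct projections.
\item[(b)] At least $3m/4$ of the words can be divided into at most $2m/\rho'$ independent blocks, each of size at most $\rho'$.
\end{enumerate}

\begin{claim}\label{claim:typical}
A random sequence of $m$ distinct words of $\Sigma$ fails to be typical with probability at most $\theta^m+2^m(2\theta)^{m/4}$.
\end{claim}

\begin{proof}
First consider $m$ independent random words of $[s]^L$. On a given group, each word repeats an earlier projection with conditional probability at most $m/s^{r+2}\le2^{-8}$. So there are at least $m/4$ repetitions with probability at most $2^m2^{-2m}$. The groups are independent, and hence (a) fails with probability at most $2^{-m\log^3s}$. By \eqref{eq:sigma}, passing to distinct words of $\Sigma$ increases probabilities by a factor of at most $2^{O(m\log^2s)}$. The result is at most $\theta^m$.

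For (b), read the words in order and keep one open block. Add the next word if the block remains independent, and discard it otherwise. When the block reaches size $\rho'$, open a new one. At most $\lceil m/\rho'\rceil\le2m/\rho'$ nonempty blocks are formed. An open block has rank less than $\rho/2$, so a word is discarded with conditional probability at most $2\theta$. The probability of at least $m/4$ discards is at most $2^m(2\theta)^{m/4}$.
\end{proof}

We can now finish the proof. Fix a typical sequence of words for the $m$ prescribed entries. Let $J$ consist of the words retained in both (a) and (b), so that $|J|\ge m/2$.

Fix $\sigma\in J$, and condition on everything except the $r+2$ vectors $h_{i,\sigma_i}$ with $i$ in the group from (a). The point $x_\sigma+\xi_\sigma$ is their sum plus a constant. The point of any other word of $J$ does not depend on at least one of them. By \eqref{eq:box} we can replace $g$ by $g_0$ one factor at a time, which gives
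\[
\E\prod_{\sigma\in J}g(x_\sigma+\xi_\sigma)\le\E\prod_{\sigma\in J}H_\sigma+mD^{-3m}.
\]

Call $\sigma$ \emph{exceptional} if $H_\sigma>3\theta$. In that case $(H_\sigma-c_0)^2\ge\theta^2$. If fewer than $m/4$ words of $J$ are exceptional, then $\prod_{\sigma\in J}H_\sigma\le(3\theta)^{m/4}$. Otherwise some block contains $i_0=\lceil\rho'/8\rceil$ exceptional words. There are at most $m2^{\rho'}\le m2^{8i_0}$ choices for such a set of words, and each choice is independent. By \cref{claim:moment} and Markov's inequality, this event has probability at most
\[
m\big(2^8\theta^{-2}2^{-RM}\big)^{i_0}+o(1)\le m2^{-RMi_0/2}+o(1)\le mD^{-5m}+o(1).
\]
We used $M\ge\log D$ in the first inequality, and $Mi_0\ge M\rho/16\ge m\log D/6400$ in the second.

Together with \cref{claim:typical}, the probability that all $m$ entries lie in $T$ is at most
\[
\theta^m+2^m(2\theta)^{m/4}+mD^{-3m}+(3\theta)^{m/4}+mD^{-5m}+o(1)\le D^{-2m}.
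\]
This completes the proof of \cref{thm:pcp}, and hence of \cref{thm:main}. \qed

\section{Hardness results for $\alpha_{\le k}(G)$ and for sparse matrices}\label{sec:cons}

\subsection{Multitasking capacity}

\begin{corollary}\label{cor:multi}
For every $\eps\in(0,1/4)$ there is an arbitrarily large constant $D$ such that it is hard to distinguish $\alpha_{\le k}(G)\ge D^{-\eps}$ from $\alpha_{\le k}(G)\le D^{-1/2+\eps}$. This holds for bounded degree graphs of left degree $D$, with $k$ linear in the number of vertices.
\end{corollary}

\begin{proof}
Apply \cref{thm:main} with parameter $\eta=\eps/2$ in place of $\eps$.

Suppose that $G$ is a $(k,D-D^\eta)$-expander. Let $M$ be a matching of size at most $k$, with left endpoints $S$. The number of edges outside $M$ spanned by its endpoints is at most $D|S|-|N(S)|\le D^\eta|S|$. Contracting $M$ gives a graph of average degree at most $2D^\eta$. By Tur\'an's theorem, $\alpha_{\le k}(G)\ge1/(2D^\eta+1)\ge D^{-\eps}$.

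Now suppose that $0<|S|\le k$ and $|N(S)|\le|S|/D$, and work in the graph induced by $S\cup N(S)$. We adapt the counting argument of \cite{ACD17}. Right vertices of degree less than $D$ carry at most half of the $D|S|$ edges. The other right degrees fall into at most $D^\eta$ dyadic intervals. Hence, for some $d\ge D$, the set $T$ of right vertices with degree in $[d,2d)$ satisfies
\[
2d|T|\ge D^{1-\eta}|S|/2.
\]

Let each vertex of $T$ choose a random neighbor in $S$. Let $M$ consist of the chosen edges whose left endpoint was chosen only once. Each chosen edge survives with probability at least $(1-1/D)^{D-1}>1/3$. Hence $|M|\ge|T|/6$ with probability at least $1/5$.

An induced matching is determined by its two vertex sets. So the expected number of induced matchings of size $j=\lceil20|T|D^{(\eta-1)/2}\rceil$ in $M$ is at most
\[
\binom{|T|}{j}\binom{|S|}{j}d^{-j}\le\Big(\frac{4e^2|T|^2D^{\eta-1}}{j^2}\Big)^j<\frac15.
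\]
Some outcome therefore has $|T|/6\le|M|\le k$ and contains no induced matching of size $j$. Thus $\alpha_{\le k}(G)\le120D^{(\eta-1)/2}\le D^{-1/2+\eps}$.
\end{proof}

To obtain sides of equal size, as in \cite{ACG18}, one can add isolated vertices.

\subsection{Codes and restricted isometry}

Let $H$ be the $|B|\times|A|$ adjacency matrix of the graph in \cref{thm:main}, with $\eps<1/2$. Its rows and columns have bounded weight.

\begin{corollary}
Over every field, it is hard to distinguish whether the code $\ker H$ has distance at most $k/D$ or greater than $k$. Over the reals, it is hard to distinguish whether $\ker H$ contains a nonzero vector with at most $k/D$ nonzero entries, or
\[
(1-2D^{\eps-1})\|x\|_1\le\|Hx\|_1/D\le\|x\|_1
\]
for all $x$ with at most $k$ nonzero entries.
\end{corollary}

\begin{proof}
If $|N(S)|<|S|$, then the columns in $S$ are linearly dependent over every field. In an expander with factor greater than $D/2$, every nonempty set of size at most $k$ has a neighbor joined to it by exactly one edge. So no such set is the support of a codeword. Finally, it is shown in \cite{BGIKS08} that a $(k,(1-\eta)D)$-expander satisfies $(1-2\eta)D\|x\|_1\le\|Hx\|_1\le D\|x\|_1$ for all $k$-sparse $x$.
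\end{proof}

\section{Conclusion and future directions}

Local sparsity makes random networks good multitaskers, codes and measurement matrices. We have shown that it cannot be recognized in the worst case, even when the alternative is the presence of a small set that shrinks. Our result has several limitations, which suggest the following problems.

\begin{itemize}
\item The reduction is randomized and takes subexponential time. We have not proved NP-hardness. Can a verifier with the properties in \cref{thm:pcp} have polynomial size?
\item The expansion is one-sided, and the right degrees are much larger than $D$. In particular, the theorem does not imply the Small Set Expansion Hypothesis. Is there a similar gap for two-sided expansion in regular graphs?
\item The constructions of \cite{ACG18} reach capacity $1/2-\eps$, while the good case of \cref{cor:multi} guarantees only $D^{-\eps}$. Is it hard to distinguish capacity $1/2-\eps$ from capacity $\eps$?
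\end{itemize}

\end{document}
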